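\documentclass[letterpaper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Ding}{Ding}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
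\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\begin{document}

\title{Stability and existence of coupled K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hultgren and Witt Nystr\"om conjectured that every $K$-polystable decomposition of the first Chern class of a Fano manifold admits coupled K\"ahler-Einstein metrics. We show that this is false for any number $k\geq 2$ of classes, even under a uniform stability assumption. We then prove a corrected statement for arbitrary, possibly irrational, decompositions: existence is equivalent to a non-uniform polystability condition, which only needs to be tested on equivariant special degenerations.
\end{abstract}

\maketitle

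\section{Introduction}

A Fano manifold carries a K\"ahler-Einstein metric exactly when it is $K$-polystable \cite{CDS,Tian}. This paper concerns the corresponding question for a system of equations introduced by Hultgren and Witt Nystr\"om \cite{HWN}. Let $X$ be a Fano manifold of dimension $n$. A \emph{decomposition} of $c_1(X)$ is a $k$-tuple of K\"ahler classes $(\alpha_i)$ with sum $c_1(X)$. It is a \emph{$\Q$-decomposition} if $\alpha_i=c_1(L_i)$ for $\Q$-line bundles $L_i$. K\"ahler metrics $\omega_i\in\alpha_i$ form a \emph{coupled K\"ahler-Einstein} (cKE) tuple if
$$ \Ric\omega_1=\ldots=\Ric\omega_k=\sum_i\omega_i. $$

\begin{definition}[\cite{HWN}]\label{def:K}
A test configuration for a $\Q$-decomposition consists of one normal $\C^*$-equivariant family $\cX\to\C$ and $\Q$-line bundles $\cL_i$, such that each $(\cX,\cL_i)$ is an ample test configuration for $(X,L_i)$. Put $\cL=\sum\cL_i$. In terms of intersection numbers on the compactification over $\PP^1$, the Donaldson-Futaki invariant is
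$$ \DF(\cX,(\cL_i))=-\sum_i\frac{\bar\cL_i^{n+1}}{(n+1)L_i^n}+\frac{(\bar\cL+K_{\bar\cX/\PP^1})\cdot\bar\cL^n}{(-K_X)^n}. $$
The decomposition is \emph{$K$-polystable} if this is always non-negative and vanishes precisely when $\cX\cong X\times\C$.
\end{definition}

It is proved in \cite{HWN} that $K$-polystability is necessary for the existence of a cKE tuple, and it is conjectured there that it is sufficient. Existence has since been characterized on toric manifolds \cite{Hul} and on certain horosymmetric ones \cite{DH}. Hashimoto \cite{Has} proposed that the $L_i$ should be allowed to degenerate on different total spaces, and Fujita and Hashimoto \cite{FH} proved a uniform version of the conjecture modified in this way. These works leave the original conjecture undecided. Our first result disproves it. Below, $J$ is the norm of a test configuration from \cite{BHJ}.

\begin{thmA}
There are a Fano manifold $X$ and a constant $c>0$ such that, for every $k\geq2$, infinitely many $\Q$-decompositions of $c_1(X)$ into $k$ classes have the following two properties.
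\begin{itemize}
\item[(i)] $\DF(\cX,(\cL_i))\geq c\,J(\cX,\cL)$ for every test configuration, and the decomposition is $K$-polystable.
\item[(ii)] The decomposition admits no coupled K\"ahler-Einstein tuple.
\end{itemize}
\end{thmA}

The manifold is an explicit double cover of a $\PP^{100}\times\PP^{100}$-bundle over a Grassmannian. Its dimension is chosen large so that crude estimates suffice, and we do not know the least dimension in which the conjecture fails.

The obstruction in Theorem~A is a divisor. For a prime divisor $F$ on a smooth birational model $\pi:X'\to X$, let $A(F)$ be its log discrepancy and put
$$ S_\alpha(F)=\frac1{\alpha^n}\int_0^\infty\vol(\pi^*\alpha-xF)\,dx,\qquad \beta(F)=A(F)-\sum_iS_{\alpha_i}(F). $$
The coupled stability threshold of \cite{RTZ} is $\delta=\inf_F A(F)/\sum_iS_{\alpha_i}(F)$.

\begin{definition}
A prime divisor $F$ over $X$ is \emph{special} if $\ord_F$ is proportional to the valuation induced by the central fiber of a test configuration for $(X,-K_X)$ whose central fiber is a klt variety. It is of \emph{product type} if $\ord_F$ is proportional to $\wt_\xi$ for a one-parameter subgroup $\xi:\C^*\to\Aut(X)$. Here $\wt_\xi(f)$ is the order at $\tau=0$ of $f(\xi(\tau)x)$ for general $x\in X$.
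\end{definition}

\begin{thmB}
Let $(\alpha_i)$ be any decomposition of $c_1(X)$, and let $G\subset\Aut(X)$ be a reductive subgroup preserving each $\alpha_i$. The following are equivalent.
\begin{itemize}
\item[(i)] $(\alpha_i)$ admits a coupled K\"ahler-Einstein tuple.
\item[(ii)] $\beta(F)\geq0$ for every prime divisor $F$ over $X$, with equality only if $F$ is of product type.
\item[(iii)] The condition in (ii) holds for all $G$-invariant special divisors.
\end{itemize}
\end{thmB}

The group $G$ may be trivial or disconnected. The implication from (iii) to (i) comes from the existence of an optimal destabilizer.

\begin{thmC}
In the setting of Theorem~B, assume that there is no coupled K\"ahler-Einstein tuple. Then $\delta\leq1$, and the infimum defining $\delta$ is attained by a $G$-invariant special divisor $F$, which is not of product type if $\delta=1$. For a $\Q$-decomposition, $\ord_F$ defines a finitely generated filtration on the section ring of each $L_i$, and $\delta$ is rational.
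\end{thmC}

Consider now $k$-tuples of normal ample test configurations $(\cX_i,\cL_i)$ for $(X,L_i)$ with unrelated total spaces. Call a $\Q$-decomposition \emph{Ding polystable} if the coupled Ding invariant of \cite{Has,FH}, recalled in \eqref{eq:ding}, is non-negative on all such tuples, and vanishes only if each $(\cX_i,\cL_i)$ becomes a product after a normalized base change.

\begin{corC}
A $\Q$-decomposition admits a coupled K\"ahler-Einstein tuple if and only if it is Ding polystable.
\end{corC}

The closest earlier results all assume a uniform inequality. Zhang \cite{Zha} showed that $\delta>1$ implies existence. Fujita and Hashimoto \cite{FH} showed that, for $\Q$-decompositions, existence is equivalent to reduced uniform Ding stability with respect to a maximal torus. Aoi and Nakamura \cite{AN} recently gave another uniform criterion when $\Aut(X)$ is finite. Theorem~B removes both the uniformity and the rationality of the classes. For $k=1$, Theorems~B and~C are known \cite{CDS,Tian,DS,Zhu,LXZ}.

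\subsection{Outline}
Sections~\ref{sec:val} and~\ref{sec:var} collect algebraic and analytic preliminaries, and Section~\ref{sec:nec} proves that (i) implies (ii) in Theorem~B. In Section~\ref{sec:ray} we construct a destabilizing ray following Berman, Boucksom and Jonsson \cite{BBJ}, with automorphisms treated in the spirit of \cite{DR,Li}. We show that this ray singles out a unique valuation. In Section~\ref{sec:fg} we replace the valuation by a special divisor. For this we adapt the construction of complements in \cite{BLX,LXZ}, and apply the finite generation theorem of Liu, Xu and Zhuang \cite{LXZ} on a projective bundle over $X$, so that it handles all the classes at once. Theorem~A is proved in Section~\ref{sec:ex}, which is independent of Sections~\ref{sec:ray} and~\ref{sec:fg}.

\section{Valuations and Test Configurations}\label{sec:val}

\subsection{Valuations}
Let $\cV$ be the set of real valuations on $\C(X)$ that are trivial on $\C$ and have finite log discrepancy $A$, with the topology of pointwise convergence. We call the positive rational multiples of the $\ord_F$, together with the trivial valuation $v_0$, divisorial. By \cite{JM}, $A$ is lower semicontinuous, and every $v\in\cV$ is a limit of divisorial valuations along which $A$ tends to $A(v)$. Since $|v(f)|\leq C_fA(v)$ for $f\in\C(X)^*$, the sets $\{A\leq C\}$ are compact.

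Let $L$ be an ample $\Q$-line bundle. Throughout, $p$ is a sufficiently divisible integer and $N_p=h^0(pL)$. A basis $(s_j)$ of $H^0(pL)$ is \emph{compatible} with a filtration if every step of the filtration is spanned by basis elements. Any two filtrations have a common compatible basis. A \emph{$p$-basis divisor} is a divisor $D=(pN_p)^{-1}\sum_j\mathrm{div}(s_j)$. The maximum $S_{L,p}(v)$ of $v(D)$ is attained when the basis is compatible with $v$. By \cite{BlJ},
$$ S_{L,p}(v)\to S_L(v)=\int_0^\infty P_L(v,x)\,dx,\qquad P_L(v,x)=\lim_p\frac{\dim\{s:v(s)\geq px\}}{N_p}. $$
Moreover, $P_L(v,\cdot)$ is log-concave, and for each $\eps>0$,
\begin{equation}\label{eq:unif}
S_{L,p}\leq(1+\eps)S_L\quad\text{on $\cV$, for all large $p$.}
\end{equation}
The quantity $L^nS_L(v)$ is homogeneous in $L$ and increases when an ample class is added to $L$. As $H^2(X,\R)=H^{1,1}(X,\R)$, it follows that $S$ extends to all K\"ahler classes, with
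\begin{equation}\label{eq:cont}
(1-\eps)S_\alpha\leq S_{\alpha'}\leq(1+\eps)S_\alpha\quad\text{on $\cV$, for $\alpha'$ near $\alpha$.}
\end{equation}
We write $S_i=S_{\alpha_i}$ and $\beta=A-\sum S_i$.

\begin{lem}\label{lem:basis}
Let $0<\gamma\leq1$ and assume that $A\geq\gamma\sum S_i$ on divisorial valuations. For every effective divisor $B$ there is a rational $\sigma>0$ with the following property. Given $v\in\cV$ and $\eps>0$, there is a $\Q$-divisor $D\geq\sigma B$ such that $(X,D)$ is klt, $-K_X-D$ is ample and $v(D)\geq(\gamma-\eps)\sum S_i(v)$. In particular, $A\geq\gamma\sum S_i$ on all of $\cV$.
\end{lem}
\begin{proof}
Fix a rational $b>0$ with $\alpha_1-2bB$ ample. Choose rational classes $L_i$ close to $\alpha_i$ with $\alpha_i-L_i$ ample. Let $D_i$ be a $p$-basis divisor of $L_i$ compatible with $v$. For $i=1$, let it also be compatible with the subspace $H^0(p(L_1-bB))$. This subspace has relative dimension at least some fixed $c_0>0$, so $D_1\geq c_0bB$. Put $D=c\sum D_i$ with $c\in(\gamma/2,\gamma)$ rational and close to $\gamma$. If the $L_i$ are close enough to the $\alpha_i$ and $p$ is large, \eqref{eq:unif} and \eqref{eq:cont} show that $(X,D)$ is klt and that $v(D)$ is as required. Finally, $-K_X-D$ is ample since $c<1$.
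\end{proof}

\subsection{Test Configurations}
We recall some facts from \cite{BHJ,BoJ}. A normal semiample test configuration $(\cX,\cL)$ for $(X,L)$ defines a filtration of each $H^0(pL)$ and a continuous function $\chi$ on $\cV$. If $(s_j)$ is a compatible basis with jumping numbers $\lambda_j$, then
\begin{equation}\label{eq:FS}
\chi(v)=\frac1p\max_j(\lambda_j-v(s_j)),\qquad E(\chi):=\frac{\bar\cL^{n+1}}{(n+1)L^n}=\lim_p\frac1{pN_p}\sum_j\lambda_j.
\end{equation}
Let $\cH(L)$ be the set of these functions. Adding line bundles on the same $\cX$ adds the functions. If the central fiber is $\sum b_j\cX_{0,j}$, each component induces a divisorial valuation $v_j$, and $\MA(\chi)$ is the probability measure with mass $b_j(\cL^n\cdot\cX_{0,j})/L^n$ at $v_j$. The energy $E$ is strictly increasing on $\cH(L)$, and it is concave in the sense that
\begin{equation}\label{eq:concave}
E(\chi')-\int\chi'\MA(\chi)\leq E(\chi)-\int\chi\MA(\chi).
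\end{equation}
Put
$$ J_v(\chi)=S_L(v)+\chi(v)-E(\chi). $$
The norm $J(\cX,\cL)$ is $J_{v_0}(\chi)$. For ample $\cL$ it vanishes only if $\cX$ is the trivial family.

For $v,w\in\cV$, choose bases $(s_j)$ compatible with both, and define
$$ d_L(v,w)=\liminf_p\,\min_{y\in\R}\frac1{pN_p}\sum_j|v(s_j)-w(s_j)-y|. $$

\begin{lem}\label{lem:two}
For $\chi\in\cH(L)$ and such bases,
\begin{equation}\label{eq:min}
E(\chi)\leq\liminf_p\frac1{pN_p}\sum_j\min\{v(s_j)+p\chi(v),\,w(s_j)+p\chi(w)\}.
\end{equation}
Consequently $J_v(\chi)\geq0$ and $J_v(\chi)+J_w(\chi)\geq d_L(v,w)$.
\end{lem}
\begin{proof}
By \eqref{eq:FS}, the filtration of $\chi$ is contained in the one defined by the function $\min\{v+p\chi(v),w+p\chi(w)\}$, and $(s_j)$ is compatible with the latter. Comparing sums of jumping numbers gives \eqref{eq:min}. The rest follows from $2\min\{a,b\}=a+b-|a-b|$.
\end{proof}

The next lemma is a form of the strict monotonicity of $S$ in \cite{BlJ} that is uniform in the class.

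\begin{lem}\label{lem:sep}
If $v\neq w$ and $\alpha$ is a K\"ahler class, then $d_L(v,w)$ is bounded below by a positive constant for all $L$ near $\alpha$.
\end{lem}
\begin{proof}
There are sections $s_\pm$ of one ample line bundle $H$ such that $x_\pm=v(s_\pm)-w(s_\pm)$ satisfy $x_+>x_-$. Fix a rational $\eps>0$ with $\alpha-2\eps H$ ample. Then $V=H^0(p(L-\eps H))$ has dimension at least $c_0N_p$, with $c_0>0$ independent of $L$. Take a basis of $V$ compatible with $v$ and $w$, and let $y_0$ be a median of $v-w$ on it. We obtain subspaces $V_\pm$ of dimension at least $c_0N_p/2$, such that $v-w\geq y_0$ on $V_+\setminus0$ and $v-w\leq y_0$ on $V_-\setminus0$.

The subspace $s_+^{p\eps}V_+\subset H^0(pL)$ meets trivially the span of those $s_j$ for which $v(s_j)-w(s_j)<y_0+p\eps x_+$. So at least $c_0N_p/2$ of the numbers $v(s_j)-w(s_j)$ are $\geq y_0+p\eps x_+$. Likewise, at least as many are $\leq y_0+p\eps x_-$. Hence $d_L(v,w)\geq c_0\eps(x_+-x_-)/2$.
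\end{proof}

\section{Variational Setting}\label{sec:var}

Let $\T$ be a maximal torus in the centralizer of $G$ in $\Aut(X)$. Replacing $G$ by $G\T$, we may assume that $\T$ is central in $G$ and contains every one-parameter subgroup commuting with $G$. Let $K$ be a maximal compact subgroup of $G$. Choose $K$-invariant K\"ahler forms $\theta_i\in\alpha_i$, and let $dV$ be the probability volume form with Ricci form $\theta=\sum\theta_i$. We normalize $dd^c$ by $dd^c\log|z|^2=\delta_0$.

Let $E_i$ be the Monge-Amp\`ere energy on the finite energy class $\cE^1(\theta_i)$, normalized by $E_i(C)=C$ on constants. For a tuple $\phi=(\phi_i)\in\prod\cE^1(\theta_i)$ we always write $\psi=\sum\phi_i$, which lies in $\cE^1(\theta)$. For $0<s\leq1$, put
\begin{gather*}
\cF_s(\psi)=-\frac1s\log\int_Xe^{-s\psi}dV,\qquad D_s(\phi)=\cF_s(\psi)-\sum_iE_i(\phi_i),\\
\bJ(\phi)=\sum_i\big(\sup_X\phi_i-E_i(\phi_i)\big).
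\end{gather*}
Thus $D_1$ is the Ding functional of \cite{HWN}. The function $s\mapsto D_s$ is decreasing, and $s\mapsto sD_s$ is concave by H\"older's inequality. We use the following standard facts \cite{BBGZ,BBEGZ}.

\begin{itemize}
\item[(V1)] The set $\{\sup\phi_i=0\text{ for all }i,\ \bJ\leq C\}$ is $L^1$-compact. On it the $E_i$ are upper semicontinuous and $\cF_s$ is continuous. The infimum of $D_s$ over $K$-invariant tuples can be computed with smooth ones.
\item[(V2)] Along a tuple of bounded weak geodesics, $E_i(\phi_i^t)$ and $\sup_X(\phi_i^t-\phi_i^0)$ are affine in $t$. By Berndtsson's theorem \cite{Ber}, applied to the subgeodesic $s\psi^t$, the function $D_s(\phi^t)$ is convex. If $\cF_1(\psi^t)$ is affine, there is a holomorphic vector field whose complex flow $g_z$ satisfies $\theta+dd^c\psi^{\mathrm{Re}\,z}=g_z^*(\theta+dd^c\psi^0)$.
\item[(V3)] A minimizer of $D_s$ among $K$-invariant tuples is a bounded solution of
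$$ \frac{(\theta_i+dd^c\phi_i)^n}{\alpha_i^n}=\frac{e^{-s\psi}dV}{\int_Xe^{-s\psi}dV},\qquad 1\leq i\leq k. $$
By convexity, any bounded solution minimizes $D_s$ among all tuples. For $s=1$ the solutions are smooth, and they are the potentials of cKE tuples.
\end{itemize}
For (V3), see \cite[\S2]{HWN}. The variational argument there applies to invariant tuples and to $s<1$, because both sides of the equation are invariant measures and so can be compared using invariant test functions.

\section{Stability when a Solution Exists}\label{sec:nec}

\begin{prop}\label{prop:nec}
If $D_s$ is bounded below, then $\delta\geq s$. If $(\alpha_i)$ admits a cKE tuple, then condition (ii) of Theorem~B holds.
\end{prop}
\begin{proof}
Let $F\subset X'$ be a prime divisor over $X$ and write $A=A(F)$. For $x\geq0$ such that $\pi^*\alpha_i-xF$ is big, let $u_{i,x}$ be the largest non-positive $\theta_i$-plurisubharmonic function whose pullback has Lelong number at least $x$ along $F$. Its non-pluripolar mass is $\vol(\pi^*\alpha_i-xF)$. By the theory of test curves \cite{RWN,DZ}, the regularized supremum $\phi_i^t=\sup^*_x(u_{i,x}+tx)$ is a weak geodesic ray with
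$$ 0\leq\phi_i^t\leq Ct,\qquad E_i(\phi_i^t)=tS_i(F). $$
Take coordinates on a polydisc in $X'$ in which $F=\{z_1=0\}$ and $\pi^*dV$ is comparable to $|z_1|^{2A-2}d\lambda$, where $d\lambda$ is Lebesgue measure. By the Schwarz lemma, $u_{i,x}\leq x\log|z_1|^2+C$ there, with $C$ independent of $x$. So $\psi^t\leq C$ on $\Omega_t=\{|z_1|^2\leq e^{-t}\}$, a set of volume comparable to $e^{-tA}$. Therefore
\begin{equation}\label{eq:slope}
D_s(\phi^t)\leq t\Big(A/s-\sum S_i(F)\Big)+C.
\end{equation}
This proves the first claim.

Now take $(\theta_i)$ to be a cKE tuple; no invariance is needed here. Then $D_1\geq D_1(0)=0$, so $\beta(F)\geq0$. Assume that $\beta(F)=0$. By \eqref{eq:slope}, the convex function $D_1(\phi^t)$ is bounded, hence zero. So $\cF_1(\psi^t)=tA$, and (V2) provides a flow $g_z$. Comparing Ricci forms gives
$$ \mu_t:=e^{tA-\psi^t}dV=g_t^*dV. $$
The maps $g_{iy}$, $y\in\R$, preserve $\theta$. Hence $g_z^{-1}$ acts diagonally on each $H^0(-pK_X)$, with eigenvalues $e^{-\lambda z/2}$ for real $\lambda$. It follows that, for $f\in\C(X)^*$, the function $-t^{-1}\log|f\circ g_t^{-1}|^2$ tends almost everywhere to a constant $w(f)$. Thus $-t^{-1}\log|f|^2$ tends to $w(f)$ in $\mu_t$-probability.

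On the other hand, substitute $z_1=e^{-t/2}\zeta$ on $\Omega_t$. Then $\mu_t$ dominates a fixed positive multiple of $|\zeta|^{2A-2}d\lambda$, and $-t^{-1}\log|f|^2$ tends almost everywhere to $\ord_F(f)$. So $w=\ord_F$. Applied to quotients of eigensections, this shows that the differences of the $\lambda$'s are integers. Hence $g_z^{-1}=\xi(e^{-z/2})$ for a one-parameter subgroup $\xi$, and $\ord_F=\wt_\xi$.
\end{proof}

\section{The Destabilizing Valuation}\label{sec:ray}

In this section we assume that $(\alpha_i)$ admits no cKE tuple. Let
$$ \gamma=\sup\{s\in(0,1]: D_s\text{ is bounded below on $K$-invariant tuples}\}. $$
For small $s$, uniform integrability gives $D_s\geq\bJ-C$, so $\gamma>0$. Let $s<\gamma$. By the concavity of $sD_s$, we have $D_s\geq\eps\bJ-C$ on invariant tuples for some $\eps>0$. By (V1) and (V3), $D_s$ is then bounded below on all tuples. Proposition~\ref{prop:nec} and Lemma~\ref{lem:basis} give
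\begin{equation}\label{eq:gamma}
A\geq\gamma\sum S_i\quad\text{on }\cV.
\end{equation}

\subsection{Construction of a Ray}
For $g\in\T$, write $g^*\theta_i=\theta_i+dd^ch_{i,g}$ with $E_i(h_{i,g})=0$, and put $g\cdot\phi_i=g^*\phi_i+h_{i,g}$. This action preserves $E_i$ and $K$-invariance. We have $\sum_i h_{i,g}=-\log(g^*dV/dV)+\kappa(g)$ for a constant $\kappa(g)$, and hence $D_1(g\cdot\phi)=D_1(\phi)+\kappa(g)$. So $\kappa:\T\to\R$ is a homomorphism.

If $\gamma=1$, then $\kappa=0$. Indeed, suppose $\kappa(g)<0$. The potentials $g^m\cdot0$ are $O(m)$, so $sD_s(g^m\cdot0)\leq m\kappa(g)+(1-s)Cm$. This tends to $-\infty$ for $s$ near $1$, which is a contradiction.

By a \emph{ray} we mean an $S^1$-invariant $\theta_i$-plurisubharmonic function $\Phi_i\leq0$ on $X\times\{|\tau|<1\}$ whose slices $\phi_i^t$, where $t=-\log|\tau|^2$, have finite energy.

\begin{lem}\label{lem:ray}
There are $K$-invariant rays $\Phi_i$ and numbers $e_i\geq0$ with $\sum e_i=1$ such that
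\begin{equation}\label{eq:ray}
\sup_X\phi_i^t=0,\qquad E_i(\phi_i^t)\geq-e_it,\qquad\cF_\gamma(\psi^t)\leq-t.
\end{equation}
If $\gamma=1$, then for every one-parameter subgroup $\xi$ of $\T$ and every $c>0$,
\begin{equation}\label{eq:gauge}
\sum_i\sup_X\big(\xi(e^{-ct/2})\cdot\phi_i^t\big)\geq0\quad\text{for almost every }t.
\end{equation}
\end{lem}
\begin{proof}
If $\gamma<1$, choose $s_j\downarrow\gamma$ and smooth invariant tuples $\phi^{(j)}$ with $D_{s_j}(\phi^{(j)})\leq-j$. If $\gamma=1$, put $s_j=1$ and take a smooth invariant minimizing sequence with $D_1(\phi^{(j)})\leq0$. Since $\kappa=0$, we may arrange in this case that
\begin{equation}\label{eq:near}
\bJ(g\cdot\phi^{(j)})\geq\bJ(\phi^{(j)})-1\quad\text{for all }g\in\T.
\end{equation}
Normalize by $\sup\phi_i^{(j)}=0$. In both cases $T_j=\bJ(\phi^{(j)})$ tends to infinity by (V1); in the second case this uses that $D_1$ has no invariant minimizer.

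Join $0$ to $\phi^{(j)}$ by geodesics $\phi^{(j),t}$, $0\leq t\leq T_j$. By (V2),
$$ \sup\phi_i^{(j),t}=0,\qquad E_i(\phi_i^{(j),t})=-e_i^{(j)}t,\qquad\cF_{s_j}(\psi^{(j),t})\leq-t, $$
where $e_i^{(j)}\geq0$ and $\sum_ie_i^{(j)}=1$. If $\gamma=1$, the paths $\xi(e^{-ct/2})\cdot\phi_i^{(j),t}$ are also geodesics starting at $0$. The sum of their suprema is linear in $t$, and it is at least $-1$ at $t=T_j$ by \eqref{eq:near}. So it is at least $-t/T_j$.

Pass to a subsequence along which the $e_i^{(j)}$ converge, the geodesics converge in $L^1_{loc}$, and almost every slice converges in $L^1(X)$. The limits are bounded above, so they extend across $\tau=0$. By (V1) and the monotonicity and continuity of $\cF_s$ in $s$, they satisfy \eqref{eq:ray} for almost every $t$, as well as \eqref{eq:gauge} when $\gamma=1$. Being convex and bounded above, $\phi_i^t$ is decreasing in $t$. So \eqref{eq:ray} holds for all $t$.
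\end{proof}

\subsection{From the Ray to a Valuation}
Let $\hat v$ be the $\C^*$-invariant extension of $v$ to $X\times\C$ with $\hat v(\tau)=1$. Its log discrepancy is $A(v)+1$. For a ray $\Phi$ and divisorial $v$, put $\varphi(v)=-\hat v(\Phi)$, where $\hat v(\Phi)$ is the generic Lelong number. We need three results from \cite[\S\S4--6]{BBJ}.

\begin{itemize}
\item[(R1)] The multiplier ideals $\cJ(m\Phi)$ are $\C^*$-invariant and cosupported on $X\times\{0\}$. The bounded continuous functions $\varphi_m(v)=-\hat v(\cJ(m\Phi))/m$ satisfy $\varphi\leq\varphi_m\leq\varphi+(A+1)/m$ on divisorial valuations.
\item[(R2)] Suppose $\Phi$ is a ray for a K\"ahler form $\theta'\in c_1(L)$, with $L$ a $\Q$-line bundle. There is an $m_0$ such that, for all sufficiently divisible $m$, the function $\frac m{m+m_0}\varphi_m$ lies in $\cH(L)$ and has energy at least $\lim_tE_{\theta'}(\phi^t)/t$.
\item[(R3)] Suppose $\Phi$ is a ray for $\theta\in c_1(X)$. The infimum of $A+\varphi$ over divisorial valuations is the supremum of those $a$ for which $\int_1^\infty e^{at}\int_Xe^{-\phi^t}dV\,dt<\infty$.
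\end{itemize}

By (R1) and density, the $\varphi_m$ converge uniformly on each set $\{A\leq C\}$. We use the limit to extend $\varphi$ to $\cV$. The inequalities in (R1) then hold on $\cV$.

Let $\varphi_i$ be the functions attached to the rays of Lemma~\ref{lem:ray}, and put
$$ f=A/\gamma+\sum_i\varphi_i. $$

\begin{prop}\label{prop:val}
The function $f$ has a unique minimizer $v\in\cV$. It is non-trivial, $K$-invariant and quasi-monomial, and it satisfies $f(v)=-1$ and $A(v)=\gamma\sum S_i(v)$. In particular $\delta=\gamma$. If $\gamma=1$, then $f(c\wt_\xi)\geq0$ for every one-parameter subgroup $\xi$ of $\T$ and every rational $c>0$.
\end{prop}
\begin{proof}
Taking $m=2k$ in (R1) gives $f\geq A/2-C$. Since $f$ is lower semicontinuous on the compact sets $\{A\leq C\}$, it attains its minimum. Applying (R3) to $\gamma\sum\Phi_i$ and using \eqref{eq:ray}, we see that the minimum is at most $-1$.

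Put $j_i(v)=S_i(v)+\varphi_i(v)+e_i$. We claim that
\begin{equation}\label{eq:ji}
j_i\geq0,\qquad j_i(v)+j_i(w)>0\quad\text{if }v\neq w.
\end{equation}
Choose a K\"ahler form $\theta'$ in a rational class $L$ with $\theta_i\leq\theta'\leq(1+\eps)\theta_i$. Expanding the mixed Monge-Amp\`ere measures in the definition of the energy gives $E_{\theta'}(u)\geq(1+C\eps)E_i(u)$ for non-positive $u\in\cE^1(\theta_i)$. So the functions in (R2) have energy at least $-(1+C\eps)e_i$. Apply Lemma~\ref{lem:two} to them and let $m\to\infty$. This gives
$$ S_L(v)+\varphi_i(v)+S_L(w)+\varphi_i(w)+2(1+C\eps)e_i\geq d_L(v,w). $$
Letting $\eps\to0$, the claim follows from \eqref{eq:cont} and Lemma~\ref{lem:sep}.

Now write
$$ f+1=\Big(A/\gamma-\sum S_i\Big)+\sum j_i. $$
By \eqref{eq:gamma} and \eqref{eq:ji}, all terms on the right are non-negative. So they all vanish at a minimizer $v$. By \eqref{eq:ji} the minimizer is unique, hence $K$-invariant. Since $\sup\phi_i^t=0$ we have $f(v_0)=0$, so $v\neq v_0$. With \eqref{eq:gamma} and Lemma~\ref{lem:basis}, this also gives $\delta=\gamma$.

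By Xu's theorem \cite{Xu}, a finite log canonical threshold of a graded sequence of ideals is computed by a quasi-monomial valuation. Apply this to the valuation ideals $\mathfrak a_\bullet(v)$, and scale the resulting valuation $w$ so that $w(\mathfrak a_\bullet(v))=1$. Then $A(w)\leq A(v)$, and $w\geq v$ on all ideals. The latter implies $\varphi_i(w)\leq\varphi_i(v)$. So $f(w)\leq f(v)$, and $v=w$ is quasi-monomial.

Finally, let $\gamma=1$. Reparametrizing the rays by $t\mapsto t/c$ replaces $f(w)$ by $f(cw)/c$, so we may take $c=1$. Put $w=\wt_\xi$. The birational map $\Xi(x,\tau)=(\xi(\tau)x,\tau)$ sends $\ord_{X\times\{0\}}$ to $\hat w$. Near a general point of $X\times\{0\}$, its Jacobian therefore vanishes to order $A(w)$, and $\Phi_i\circ\Xi$ has Lelong number $-\varphi_i(w)$. Since $\kappa=0$, on some fixed open set $U\subset X$ and for large $t$ we get
$$ \sum_i\xi(\tau)\cdot\phi_i^t=\xi(\tau)^*\psi^t-\log\frac{\xi(\tau)^*dV}{dV}\leq f(w)t+C. $$
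The supremum of a $\theta_i$-plurisubharmonic function exceeds its mean over $U$ by a bounded amount. Thus \eqref{eq:gauge} forces $f(w)\geq0$.
\end{proof}

\section{Finite Generation and Existence}\label{sec:fg}

Let $v$ be the valuation of Proposition~\ref{prop:val}. Choose a projective log resolution $\pi:X'\to X$ and a simple normal crossing divisor $Z$ containing the exceptional locus, such that $v$ is monomial at the generic point $\mathfrak p$ of a stratum $\{z_1=\ldots=z_r=0\}$, with rationally independent weights $a\in\R_{>0}^r$. Write $v_b$ for the monomial valuation with weights $b$, so that $v=v_a$. The function $A(v_b)$ is linear in $b$.

\subsection{Complements}
A \emph{$\Q$-complement} of a pair $(M,\Delta)$ is an effective $\Q$-divisor $\Gamma\sim_\Q-K_M-\Delta$ such that $(M,\Delta+\Gamma)$ is lc. Given a log smooth model $(M',Z)$, the complement is \emph{special} if its strict transform dominates an effective ample $\Q$-divisor whose support contains no stratum of $Z$. We use two results of Liu, Xu and Zhuang. The first is a consequence of the ACC theorems of \cite{HMX}.

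\begin{lem}[{\cite[\S3]{LXZ}}]\label{lem:acc}
Let $M$ be $\Q$-factorial and of Fano type, let $\Delta$ be an effective $\Q$-divisor, and let $F$ be a reduced divisor. There is a rational $\eps_0\in(0,1)$, depending only on $\dim M$ and the set of coefficients of $\Delta$, such that if $(M,\Delta+(1-\eps_0)F)$ has a $\Q$-complement, then so does $(M,\Delta+F)$.
\end{lem}

\begin{thm}[{\cite[Theorem 4.2]{LXZ}}]\label{thm:lxz}
Let $(M,\Delta)$ be a log Fano pair, and let $R$ be the section ring of a Cartier multiple of $-K_M-\Delta$. Let $w$ be monomial on a log smooth model $(M',Z)$ and an lc place of a $\Q$-complement that is special for this model. Then $\gr_wR$ is finitely generated and the induced degeneration of $(M,\Delta)$ is klt.
\end{thm}

The next proof is the argument of \cite{BLX,LXZ}, with Lemma~\ref{lem:basis} as its input.

\begin{lem}\label{lem:compl}
For every effective divisor $B$ on $X$, there are a rational $\sigma>0$ and a $\Q$-complement $\Gamma\geq\sigma B$ of $X$ having $v_b$ as an lc place for all $b$ near $a$.
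\end{lem}
\begin{proof}
Take $\sigma$ from Lemma~\ref{lem:basis}, and take $\eps_0$ from Lemma~\ref{lem:acc} for the coefficients of $\sigma B$. For an lc pair $(X,D)$, the function $q_D(b)=A(v_b)-v_b(D)$ is convex and homogeneous, and it lies between $0$ and $A(v_b)$. So it is Lipschitz on a fixed neighborhood of $a$, with a constant $C$ independent of $D$.

The ray $\R_{\geq1}a$ is dense modulo $\Z^r$. Hence, for any $\eps'>0$, there are finitely many $b_j\in\Z_{>0}^r$ and $t_j\geq1$ such that $|b_j-t_ja|<\eps'$ and $0$ lies in the convex hull of the vectors $b_j-t_ja$. Then $a$ lies in the cone spanned by the $b_j$, and
$$ q_D(b_j)\leq t_jq_D(a)+C\eps'. $$
Since $A(v)=\gamma\sum S_i(v)$, Lemma~\ref{lem:basis} allows us to make $q_D(a)$ arbitrarily small. Choose first $\eps'$ and then $D$ so that $q_D(b_j)<\eps_0$ for all $j$. Each $v_{b_j}$ is a positive integer multiple of some $\ord_{F_j}$, so $F_j$ has log discrepancy less than $\eps_0$ for $(X,D)$.

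By \cite{BCHM} there is a $\Q$-factorial model $M\to X$ extracting exactly those $F_j$ that are exceptional. It is of Fano type. Let $F$ be the reduced sum of the $F_j$, and let $\Delta$ be the strict transform of $\sigma B$ with the components of $F$ removed. Adding to $D$ a general member of $|-K_X-D|_\Q$ and pulling back shows that $(M,\Delta+(1-\eps_0)F)$ has a $\Q$-complement. Hence so does $(M,\Delta+F)$. Pushing forward, we obtain $\Gamma\geq\sigma B$ with $q_\Gamma(b_j)=0$ for all $j$. By convexity $q_\Gamma(a)=0$. As $q_\Gamma$ is rationally piecewise linear, it is linear near $a$. Being non-negative, it vanishes there.
\end{proof}

\subsection{Passing to a Special Divisor}
Choose ample line bundles $H_1,\ldots,H_l$, with $l\geq2$, spanning a cone that contains every $\alpha_i$ in its interior. After scaling them, we have $-K_X=\sum c_jH_j$ with rational $c_j\in(0,1)$.

\begin{prop}\label{prop:fg}
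There is a neighborhood $U$ of $a$ with the following properties.
\begin{itemize}
\item[(a)] For every rational $L$ in the cone spanned by the $H_j$ and every $b\in U$, the filtration of $v_b$ on the section ring of $L$ is finitely generated. Moreover, $S_L(v_b)$ is linear in $b\in U$.
\item[(b)] For rational $b\in U$, the valuation $v_b$ is a multiple of $\ord_F$ for a $G$-invariant special divisor $F$.
\end{itemize}
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:compl} to $B=\pi_*Q+H$, where $Q$ is a general very ample divisor on $X'$ and $H\in|-mK_X|$ is general, with $m$ large. The resulting $\Gamma$ is special for $(X',Z)$. By Theorem~\ref{thm:lxz}, $v_b$ comes from a special divisor when $b$ is rational and near $a$.

Let $\varpi:P=\PP(H_1\oplus\ldots\oplus H_l)\to X$ be the projective bundle, with ample tautological class $\zeta$ and coordinate divisors $P_j\sim\zeta-\varpi^*H_j$. For $\Delta=\sum(1-c_j)P_j$ we have $-K_P-\Delta\sim_\Q(\sum c_j)\zeta$. So $(P,\Delta)$ is log Fano, and the corresponding section ring is
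$$ R=\bigoplus_{m_1+\ldots+m_l\in d\Z_{\geq0}}H^0\Big(X,\sum m_jH_j\Big) $$
for a suitable $d$. Let $\tilde v$ be the monomial valuation with weights $a$ on the model $P'=P\times_XX'$, taken with the preimage of $Z$. On $R$, it is the minimum of $v$ over the summands.

Put $\eta=m\sigma\in(0,1)$, and let $W$ be a general member of $|-K_P-\Delta|_\Q$. Then
$$ \Gamma_P=\varpi^*(\Gamma-\sigma H)+(1-\eta)\sum c_jP_j+\eta W $$
is a $\Q$-complement of $(P,\Delta)$. Since $v(H)=0$, it has $\tilde v$ as an lc place. Its strict transform on $P'\subset P\times X'$ dominates the sum of the pullbacks of $\sigma Q$ and $\eta W$. This sum is ample and contains no stratum. By Theorem~\ref{thm:lxz}, $\gr_vR$ is finitely generated.

Lift homogeneous generators of $\gr_vR$ to sections $f_1,\ldots,f_N$, and trivialize the $H_j$ at $\mathfrak p$. As $a$ has rationally independent entries, the $v$-initial form of any section $s\neq0$ is a single term $c(s)z^{\nu(s)}\in\C(\mathfrak p)[z_1,\ldots,z_r]$. For $b$ in a neighborhood $U$ of $a$, each $f_j$ has the same initial form for $v_b$ as for $v$. The same then holds for all monomials in the $f_j$. In each degree, choose such monomials whose initial forms are a basis of that degree of $\gr_vR$. They form a basis of sections that is compatible with every $v_b$, $b\in U$, and on them $v_b(s)=\langle b,\nu(s)\rangle$. This proves (a).

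It remains to prove $G$-invariance. Repeat the last paragraph for the anticanonical ring. Its filtration by $v$ is $K$-invariant, hence $G$-invariant. Since $G$ is reductive, we may choose the $f_j$ to form bases of $G$-submodules, each of which maps injectively to one graded piece of $\gr_v$. Then $\nu$ is constant on the non-zero elements of each such submodule. After shrinking $U$, every step of the filtration by $v_b$ is a sum of products of these submodules. So it is $G$-invariant, and therefore so is $v_b$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
By Proposition~\ref{prop:fg}(a) and \eqref{eq:cont}, the function $A(v_b)-\delta\sum S_i(v_b)$ is linear on $U$. It is non-negative and vanishes at $a$, so it is identically zero. Thus every rational $b\in U$ gives a $G$-invariant special divisor $F$ computing $\delta=\gamma\leq1$. For a $\Q$-decomposition, $S_i(F)$ is the energy of the test configuration defined by a finitely generated filtration. So it is rational, and hence so is $\delta$.

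Let $\delta=1$. Since $f(v_b)\to-1$ as $b\to a$, we may choose $b$ with $f(v_b)<0$. Suppose that $v_b=c\wt_\xi$. Then $G$ lies in the stabilizer in $\Aut(X)$ of the weight filtration of $\xi$ on $H^0(-pK_X)$. This stabilizer is the semidirect product of the centralizer of $\xi$ and a unipotent group. As $G$ is reductive, we can conjugate $\xi$ by an element of the unipotent group so that it commutes with $G$. This does not change $\wt_\xi$. But then $\xi$ lies in $\T$, which contradicts Proposition~\ref{prop:val}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Proposition~\ref{prop:nec} shows that (i) implies (ii), and (ii) clearly implies (iii). By Theorem~C, if (i) fails then so does (iii).
\end{proof}

\begin{proof}[Proof of Corollary~C]
For test configurations with functions $\chi_i\in\cH(L_i)$, the coupled Ding invariant is
\begin{equation}\label{eq:ding}
\Ding=\min_v\Big(A(v)+\sum\chi_i(v)\Big)-\sum E(\chi_i)=\min_v\Big(\beta(v)+\sum J_v(\chi_i)\Big),
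\end{equation}
where $v$ runs over divisorial valuations.

Suppose there is no cKE tuple. The divisor $F$ of Theorem~C defines test configurations with $J_{\ord_F}(\chi_i)=0$. So $\Ding\leq\beta(F)$. Either $\beta(F)<0$, or $\beta(F)=0$ and $F$ is not of product type. In both cases Ding polystability fails.

Suppose there is a cKE tuple. Then $\Ding\geq0$ by Theorem~B and Lemma~\ref{lem:two}. If equality holds, a minimizing $v$ is trivial or of the form $c\wt_\xi$, and $J_v(\chi_i)=0$. Let $\chi_{v,i}\in\cH(L_i)$ be defined by the filtration of $v$. Then $\chi_i\leq\chi_{v,i}+\chi_i(v)$, and both sides have the same energy. So they are equal, which means that $(\cX_i,\cL_i)$ is a product after a normalized base change.
\end{proof}

\section{$K$-polystable Decompositions without Solutions}\label{sec:ex}

Here we prove Theorem~A. All valuations in this section are divisorial.

\subsection{The Manifold}
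Put $m=100$ and $r=800$. Let $Y$ be the manifold of triples $(\ell,W',W)$ of subspaces of $\C^{m+r+1}$, of dimensions $1$, $m$ and $m+1$, such that $\ell\subset W$ and $W'\subset W$. It is a $\PP^m\times\PP^m$-bundle over the Grassmannian of the $W$'s. Let $H_1,H_2,H_3$ be the duals of $\ell$, $\det W'$ and $\det W$, and write $(a_1,a_2,a_3)$ for the class $\sum a_jH_j$. Such a class is ample if all $a_j>0$ and semiample if all $a_j\geq 0$ are rational. Restricting to a fiber shows that it is not big if $\min\{a_1,a_2\}\leq0$.

The locus $F_Y=\{\ell\subset W'\}$ is a flag manifold. It is the zero divisor of the map $\ell\to W/W'$. From the relative Euler sequences and adjunction,
$$ F_Y=(1,1,-1),\qquad-K_Y=(m+1,m+1,r),\qquad-K_{F_Y}=(m,m,r+1). $$
Let $\Theta=(m-1,m-1,r-1)$. Let $X\to Y$ be the double cover branched along a general member of $|2\Theta|$, and let $F\subset X$ be the preimage of $F_Y$, a smooth prime divisor. We use the same notation for classes and their pullbacks. Then $X$ is a Fano manifold with
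$$ L:=-K_X=(2,2,1). $$
For $0\leq x\leq\frac12$, put
$$ L_\pm=(1\pm x,\,1\mp x,\,\tfrac12),\qquad L_1=L_+,\qquad L_2=\ldots=L_k=\frac{L_-}{k-1}. $$
This is a decomposition of $c_1(X)$, and $\sum S_i=S_{L_+}+S_{L_-}$.

For an ample class $N=(a_1,a_2,a_3)$, put $T_N=\min\{a_1,a_2\}$. The class $N-tF$ is ample for $0\leq t<T_N$ and is not big for $t\geq T_N$. Hence, on compatible bases of $H^0(pN)$, the numbers $\ord_F(s_j)/p$ equidistribute to the probability measure
$$ d\nu_N=\frac{n\,(N-tF)^{n-1}\cdot F}{N^n}\,dt\quad\text{on }[0,T_N], $$
whose mean is $S_N(F)$. The key feature of the example is that
\begin{equation}\label{eq:T}
\sum_iT_{L_i}=2-2x<2=T_L\quad\text{for }x>0.
\end{equation}

\begin{lem}\label{lem:wall}
Let $\Sigma(x)=S_{L_+}(F)+S_{L_-}(F)$. There is an $x_0\in(0,\frac12)$ such that $\Sigma(x_0)=1$ and $\Sigma>1$ on $[0,x_0)$.
\end{lem}
\begin{proof}
The function $\Sigma$ is continuous, and $\Sigma(\frac12)<1$ by \eqref{eq:T}. So it suffices to show that $\Sigma(0)=S_L(F)$ exceeds $1$. By the Weyl dimension formula, the degree of $(a_1,a_2,a_3)$ on $F_Y$ is a constant multiple of
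$$ a_1^{m-1}a_2^{m-1}a_3^{r}(a_1+a_2)(a_2+a_3)^{(m-1)r}(a_1+a_2+a_3)^r. $$
In the variable $y=2-t\in[0,2]$ we have $L-tF=(y,y,3-y)$. So $\nu_L$ has density proportional to $y^{2m-1}(9-y^2)^r$. Thus $u=y^2/9$ has the Beta distribution with density proportional to $u^{m-1}(1-u)^r$, conditioned on $u\leq4/9$. Its mean is at most $m/(m+r+1)<1/9$. Hence $y$ has mean less than $1$, and $S_L(F)>1$.
\end{proof}

\subsection{Estimates Transverse to the Divisor}
Put $\rho(v)=A(v)-v(F)\geq0$. From now on $x$ is rational. We will show that, near $x_0$, only valuations close to multiples of $\ord_F$ can destabilize.

\begin{lem}\label{lem:cover}
Let $M'\to M$ be a double cover of projective manifolds, branched along a smooth member of $|2\Theta|$ with $\Theta$ effective. Let $N$ be ample on $M$, and let $v$ be the restriction of a non-trivial valuation $v'$ on $M'$. Then $A(v)\leq2A(v')$ and $S_N(v')\leq8S_N(v)$.
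\end{lem}
\begin{proof}
If $R$ is the branch divisor, then $A(v')=A(v)-v(R)/2$ and $v(R)\leq A(v)$. This gives the first inequality.

Let $\iota$ be the involution, let $z$ be the section of $\Theta$ on $M'$ defining the ramification divisor, and let $W=\{s\in H^0(M',pN):v'(s)\geq pt\}$. The space $W\cap\iota W$ is spanned by eigenvectors of $\iota$, and these lie in $H^0(M,pN)$ or in $zH^0(M,pN-\Theta)$. Counting dimensions gives
$$ 2P_N(v',t)-1\leq P_N(v,t')\leq S_N(v)/t'\qquad\text{for }0<t'<t. $$
So $P_N(v',t_0)\leq3/4$ for $t_0=2S_N(v)$. By log-concavity, $P_N(v',t)\leq(3/4)^{t/t_0}$ for $t\geq t_0$. Integrating, we get $S_N(v')\leq t_0\big(1+\frac{3}{4\log(4/3)}\big)\leq4t_0$.
\end{proof}

Call a class $(a_1,a_2,a_3)$ \emph{small} if $0<a_j<2$ for all $j$. The next lemma is an instance of the method of Abban and Zhuang \cite{AZ}. It holds equally for $(X,F)$ and for $(Y,F_Y)$, and we state it for the former.

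\begin{lem}\label{lem:AZ}
Assume that $S_{N|_F}\leq c\,A_F$ on valuations of $F$, for all small $N$. Let $c'>c$ be rational and let $p$ be large. For every $p$-basis divisor of $L_\pm$ compatible with $\ord_F$, written as $D=S_{L_\pm,p}(F)F+D'$, the pair $(X,F+D'/c')$ is plt near $F$.
\end{lem}
\begin{proof}
Divide $[0,1-x]$ into short intervals $I_a$. Choose small rational classes $N_a$ that are slightly larger than $L_\pm-tF$, in each coordinate, for all $t\in I_a$. The basis elements vanishing to order exactly $j$ along $F$ induce linearly independent sections of $(pL_\pm-jF)|_F$. If $j/p\in I_a$, we embed these in $H^0(F,pN_a)$ by multiplying with a section. So for every valuation $w$ on $F$,
$$ w(D'|_F)\leq\sum_a\frac{(p|I_a|+1)\,h^0(F,pN_a)}{h^0(X,pL_\pm)}\,S_{N_a|_F,p}(w). $$
As $p\to\infty$, the sum of the coefficients tends to a number close to the total mass of $\nu_{L_\pm}$, which is $1$. By \eqref{eq:unif}, which holds on any projective manifold, $(F,D'|_F/c')$ is klt. Inversion of adjunction \cite[Theorem 5.50]{KM} completes the proof.
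\end{proof}

\begin{prop}\label{prop:trans}
For every valuation $v$ on $X$,
$$ \beta(v)\geq(1-\Sigma(x))\,v(F)+\tfrac15\rho(v). $$
\end{prop}
\begin{proof}
It suffices to show that $S_{L_\pm}(v)\leq S_{L_\pm}(F)v(F)+\frac25\rho(v)$.

If $N$ is small, $(50N,-K_{F_Y}-50N)$ is a decomposition of $c_1(F_Y)$. The metrics in these classes that are invariant under the unitary group form a cKE tuple, since invariant volume forms are proportional and each class contains only one invariant form. Proposition~\ref{prop:nec} gives $S_N\leq A/50$ on $F_Y$. By Lemma~\ref{lem:cover}, $S_N\leq\frac{16}{50}A$ on $F$.

Suppose the center of $v$ lies in $F$. Take $D$ compatible with both $\ord_F$ and $v$. By Lemma~\ref{lem:AZ}, $(X,F+3D')$ is plt near $F$, so $v(D')\leq\rho(v)/3$. Letting $p\to\infty$ gives the claim.

Suppose the center of $v$ does not lie in $F$, so that $\rho(v)=A(v)$. Let $w$ be the restriction of $v$ to $Y$. Take a basis divisor $D$ on $Y$ compatible with $\ord_{F_Y}$ and $w$. By Lemma~\ref{lem:AZ}, $(Y,F_Y+45D')$ is plt near $F_Y$. All coordinates of the class of $D'$ are less than $2$, so $-(K_Y+F_Y+45D')$ is ample. By the Koll\'ar-Shokurov connectedness theorem \cite[Theorem 5.48]{KM}, the non-klt locus is connected, so it equals $F_Y$. Hence $w(D)=w(D')\leq A(w)/45$, and so $S_{L_\pm}(w)\leq A(w)/45$. Lemma~\ref{lem:cover} now gives $S_{L_\pm}(v)\leq\frac{16}{45}A(v)\leq\frac25\rho(v)$.
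\end{proof}

For a valuation $v$ on $X$, write $\bar v=v(F)\ord_F$.

\begin{lem}\label{lem:retract}
There is a constant $C_0$, independent of $x$, such that for $N\in\{L,L_+\}$, $\chi\in\cH(N)$ and all $v$,
$$ S_N(\bar v)\leq S_N(v),\qquad\chi(\bar v)\leq\chi(v)+C_0\rho(v). $$
\end{lem}
\begin{proof}
Write an effective $D\sim_\Q N$ as $tF+D'$, with $F$ not a component of $D'$. The degrees of $D'$ and $D'|_F$ are uniformly bounded, and hence so are their multiplicities at all points. So $(X,D'/C_0)$ and $(F,D'|_F/C_0)$ are klt for a uniform $C_0$. By inversion of adjunction, $(X,F+D'/C_0)$ is lc. This gives $\bar v(D)\leq v(D)\leq\bar v(D)+C_0\rho(v)$. The lemma follows from \eqref{eq:FS}.
\end{proof}

\subsection{The Donaldson-Futaki Invariant}
\begin{proof}[Proof of Theorem~A]
Let $x\in[x_0/2,x_0)$ be rational. By Lemma~\ref{lem:wall}, $\beta(F)=1-\Sigma(x)<0$. So there is no cKE tuple, by Proposition~\ref{prop:nec}. We will prove (i) for all $x$ close enough to $x_0$. The constants
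$$ c_1=\min_{y\in\R}\int|t-y|\,d\nu_{L_+}(t),\qquad c_2=\int\max\{t-(2-2x),0\}\,d\nu_L(t) $$
are bounded below by positive numbers independent of $x$ and $k$. For $c_2$ this is \eqref{eq:T}.

Let $(\cX,(\cL_i))$ be a test configuration, with functions $\chi_i\in\cH(L_i)$. Put $\chi=\sum\chi_i\in\cH(L)$ and $\mu=\MA(\chi)$. The $\Q$-divisor $\cL+K_{\cX/\C}$ is supported on the central fiber. Its coefficient along a component of multiplicity $b_j$ is $b_j(A(v_j)+\chi(v_j))+b_j-1$. Hence
$$ \DF\geq\int(A+\chi)\,d\mu-\sum E(\chi_i)=\int\Big(\beta(v)+\sum J_v(\chi_i)\Big)d\mu(v). $$
Define non-negative numbers
$$ a=\int v(F)\,d\mu,\qquad b=\int\rho(v)\,d\mu,\qquad j=\int J_v(\chi_1)\,d\mu. $$
Proposition~\ref{prop:trans} and Lemma~\ref{lem:two} give
\begin{equation}\label{eq:DF}
\DF\geq(1-\Sigma(x))\,a+\tfrac15(b+j).
\end{equation}
We now bound $a$ in terms of $b+j$. The idea is that if $b+j$ is small, then $\mu$ is close to the Dirac mass at $a\ord_F$, and \eqref{eq:T} forbids this.

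First, Lemma~\ref{lem:two} gives $J_{\bar v}(\chi_1)+J_{\bar w}(\chi_1)\geq c_1|v(F)-w(F)|$, while Lemma~\ref{lem:retract} gives $J_{\bar v}(\chi_1)\leq J_v(\chi_1)+C_0\rho(v)$. Integrating against $\mu\otimes\mu$, we get
\begin{equation}\label{eq:conc}
\int|v(F)-a|\,d\mu\leq\frac2{c_1}(j+C_0b).
\end{equation}

Second, \eqref{eq:FS} implies $\chi_i(v_0)-\chi_i(\bar v)\leq T_{L_i}v(F)$. Since $\chi=\sum\chi_i$, it follows that
\begin{equation}\label{eq:osc}
\chi(v_0)-\chi(\bar v)\leq(2-2x)\,v(F).
\end{equation}
Applying \eqref{eq:min} to $\chi$, $\bar v$ and $v_0$, we obtain
$$ E(\chi)-\chi(\bar v)\leq v(F)\int\min\{t,2-2x\}\,d\nu_L=v(F)\,(S_L(F)-c_2). $$
By Lemma~\ref{lem:retract}, this yields
\begin{equation}\label{eq:upper}
E(\chi)-\int\chi\,d\mu\leq a\,(S_L(F)-c_2)+C_0b.
\end{equation}

Third, $a$ is rational and $L-tF$ is semiample for rational $t\in[0,2]$. So $\chi'(v)=2\max\{a-v(F),0\}$ belongs to $\cH(L)$. Its filtration is that of $a\ord_F$, whence $E(\chi')=aS_L(F)$. By \eqref{eq:concave},
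\begin{equation}\label{eq:lower}
E(\chi)-\int\chi\,d\mu\geq aS_L(F)-2\int|v(F)-a|\,d\mu.
\end{equation}

Together, \eqref{eq:conc}, \eqref{eq:upper} and \eqref{eq:lower} give $a\leq C_1(b+j)$, with $C_1$ independent of $x$, $k$ and the test configuration. If $x$ is so close to $x_0$ that $\Sigma(x)-1\leq1/(10C_1)$, then \eqref{eq:DF} gives $\DF\geq(b+j)/10$. On the other hand, \eqref{eq:concave} with $\chi'=0$, \eqref{eq:osc} and Lemma~\ref{lem:retract} give
$$ J(\cX,\cL)\leq\int(\chi(v_0)-\chi)\,d\mu\leq2a+C_0b\leq(2C_1+C_0)(b+j). $$
This proves the inequality in (i).

In particular $\DF\geq0$, and equality forces $\cX$ to be trivial. Conversely, suppose that $\cX\cong X\times\C$. Then $\DF$ depends only on the $\C^*$-action on the central fiber $X$, and it changes sign when that action is inverted. Both values are non-negative, so $\DF=0$. Thus the decomposition is $K$-polystable.
\end{proof}

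\end{document}
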